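\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\din}{d^{\mathrm{in}}}
\newcommand{\dout}{d^{\mathrm{out}}}

\title{Length-Bounded Two-Face Paths and Minimum Bisection\\ in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an undirected planar graph with $n$ vertices and unit edge lengths. Let $s_1,s_2$ lie on one face of $G$ and $t_1,t_2$ on another. Two vertex-disjoint $(s_i,t_i)$-paths of minimum total length can be found in $O(n\log n)$ time. We prove that the length of the longer path cannot be minimized in polynomial time unless $\mathrm{FPT}=\mathrm{W}[1]$, nor in $n^{o(\sqrt{\log n})}$ time unless the Exponential Time Hypothesis fails. We prove the same lower bounds for two classical problems whose complexity in planar graphs has been open for decades: minimum bisection and densest $k$-subgraph.
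\end{abstract}

\section{Introduction}

In the \emph{shortest vertex-disjoint paths problem}, we are given a graph with edge lengths and $k$ pairs $(s_i,t_i)$ of terminals, and we must join the pairs by disjoint paths that are short. Two objectives are standard: the sum of the lengths, and their maximum.

For the sum, Colin de Verdi\`ere and Schrijver~\cite{CS} gave an $O(kn\log n)$ algorithm for planar graphs in which the $s_i$ lie on one face and the $t_i$ on another. Other placements of the terminals were treated by Kobayashi and Sommer~\cite{KS}, Borradaile et al.~\cite{BNZ}, and Datta et al.~\cite{DIKM}.

The maximum is less well understood. Minimizing it is equivalent to deciding whether each path can be kept within its own length bound. With lengths written in binary, this contains the partition problem, so the question of interest concerns unit lengths. In that setting the problem is NP-hard for two paths in general graphs, as shown by Li et al.~\cite{LMS}, and in planar graphs when $k$ is part of the input, as shown by van der Holst and de Pina~\cite{HP}. For two paths with unit lengths, it is solvable in polynomial time in the following cases:
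\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}
\item the graph is directed and acyclic~\cite{LMS};
\item\label{oneface} the graph is planar and the four terminals lie on one face~\cite{HP};
\item each bound equals the distance between the corresponding terminals~\cite{ET} (see \cite{PSW,NZ} for recent planar algorithms).
\end{enumerate}
To our knowledge, neither an algorithm nor a hardness result was known for planar graphs with unit lengths and a fixed number $k\ge2$ of pairs; see~\cite{KS} for an overview. We show that case~(\ref{oneface}) does not extend even to the two-face instances of~\cite{CS}.

\begin{theorem}\label{thm_paths}
Consider the following problem. Given an undirected plane graph with $n$ vertices, two vertices $s_1,s_2$ on a face $s$, two vertices $t_1,t_2$ on a face $t\ne s$, and an integer $L$, decide whether there are vertex-disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$, each with at most $L$ edges.

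This problem has no polynomial-time algorithm unless $\mathrm{FPT}=\mathrm{W}[1]$. It has no $n^{o(\sqrt{\log n})}$-time algorithm unless the Exponential Time Hypothesis (ETH) fails.
\end{theorem}

In particular, under either hypothesis, the min-max problem in planar graphs has neither a pseudo-polynomial algorithm nor a fully polynomial approximation scheme.

The source of this hardness also accounts for two better-known problems. A \emph{bisection} of a graph is a partition of its vertices into two parts of equal size, and its \emph{width} is the number of edges between the parts. Finding a bisection of minimum width was proved NP-hard in 1976~\cite{GJS}. It remains NP-hard in unit disk graphs~\cite{DM}, and it is polynomial in graphs of bounded treewidth~\cite{JKLS} and in grid graphs without holes~\cite{PS}. Whether it is polynomial in planar graphs is a long-standing question~\cite{PS,FKM,DM}. The \emph{densest $k$-subgraph problem} asks for $k$ vertices that span as many edges as possible. It is NP-hard in general~\cite{CP}. In planar graphs, hardness was known only when the subgraph is required to be connected~\cite{KB}.

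\begin{theorem}\label{thm_cuts}
Both conclusions of Theorem~\ref{thm_paths} hold for each of the following problems:
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item\label{bis} minimum bisection in connected, unweighted planar graphs;
\item\label{dense} densest $k$-subgraph in unweighted planar graphs of maximum degree five.
\end{enumerate}
\end{theorem}

Papadimitriou and Sideri~\cite{PS} reduced planar bisection, in polynomial time, to bisection of grid graphs with holes, so the bounds hold for these graphs too. We do not prove that any of the three problems is NP-hard: our reductions start from the clique problem and take time exponential in the square of the clique size.

The proof runs as follows. All three problems contain the task of finding, in a planar digraph, a set of vertices that no arc leaves and that has a prescribed weight (Section~\ref{sec_prelim}). We show that this task is hard (Section~\ref{sec_closed}). A single weight equation can force the choice of exactly one vertex in each of $q$ groups, at the price of weights of order $2^q$. Two planar gadgets then copy such a choice in four directions and test any relation between two choices. We next encode the set by two paths that wind many times around a cylinder (Section~\ref{sec_paths}), by a balanced cut (Section~\ref{sec_bis}), and by a dense subgraph (Section~\ref{sec_dense}).

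Several ingredients are classical. The grid form of the clique problem is due to Marx~\cite{M}. The relation between closed sets and cuts goes back to Picard~\cite{P}, and that between dense subgraphs and orientations to Hakimi~\cite{H}. Without planarity, closed sets of prescribed weight are hard by a reduction from cliques, as for the partially ordered knapsack problem~\cite{JN}. Storing several equations in the digits of one is folklore, and excluding polynomial time by a reduction of subexponential size is in the spirit of~\cite{PY}.

\section{Preliminaries}\label{sec_prelim}

We write $[N]=\{1,\ldots,N\}$. All digraphs have a simple underlying graph. For a set $S$ of vertices, $\dout(S)$ and $\din(S)$ are the numbers of arcs leaving and entering $S$. The set $S$ is \emph{closed} if $\dout(S)=0$. For a function $w$ on the vertices, $w(S)=\sum_{v\in S}w(v)$.

An instance $(D,w,\tau)$ of the \emph{exact closure problem} consists of a planar digraph $D=(V,A)$, weights $w\in\ZZ^V$, and an integer $\tau$. It asks for a closed set $S$ with $w(S)=\tau$. Numbers are written in unary: the \emph{size} of the instance is $|V|+|\tau|+\sum_v|w(v)|$.

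The first lemma shows that a bounded number of equations can be merged into one, with a polynomial increase in size.

\begin{lemma}\label{lem_merge}
Let $w,w'\in\ZZ^V$, let $\tau,\tau'\in\ZZ$, and let $B>|\tau|+\sum_v|w(v)|$ be an integer. A set $S\subseteq V$ satisfies $(w+Bw')(S)=\tau+B\tau'$ if and only if $w(S)=\tau$ and $w'(S)=\tau'$.
\end{lemma}
\begin{proof}
If the merged equation holds, then $w(S)-\tau$ is a multiple of $B$ of absolute value less than $B$. So it is zero, and both equations follow. The converse is clear.
\end{proof}

We can also make the weights positive.

\begin{lemma}\label{lem_positive}
Let $(D,w,\tau)$ be an instance with vertex set $V$ of size $n$. Add $n$ isolated vertices of weight zero. We can compute integer \emph{masses} $m(v)\ge n+3$ on the $2n$ vertices and an integer $\mu$, all polynomial in the size of the instance, such that:
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
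\item every set $S$ with $m(S)=\mu$ satisfies $w(S)=\tau$;
\item every set $S\subseteq V$ with $w(S)=\tau$ can be completed, with new vertices, to a set of mass $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $B=|\tau|+\sum_v|w(v)|+n+3$, $m(v)=w(v)+B$, and $\mu=\tau+Bn$. By Lemma~\ref{lem_merge}, $m(S)=\mu$ if and only if $w(S)=\tau$ and $|S|=n$.
\end{proof}

Our starting point is the \emph{grid problem}. We are given integers $\kappa\ge2$ and $N$ and, for each edge $xy$ of the $\kappa\times\kappa$ grid graph $\Gamma$, a relation $R_{xy}\subseteq[N]^2$. We must assign a value in $[N]$ to each vertex of $\Gamma$ so that, for each edge $xy$, the pair of values of $x$ and $y$ belongs to $R_{xy}$.

The next proposition follows from standard arguments~\cite{M,Book}. We include the proof because we need $\kappa$ to grow with the instance.

\begin{proposition}\label{prp_grid}
Let $\Pi$ be a decision problem. Assume that an instance of the grid problem can be transformed, in $2^{O(\kappa^2)}N^{O(1)}$ time, into an equivalent instance of $\Pi$. Then $\Pi$ has no polynomial-time algorithm unless $\mathrm{FPT}=\mathrm{W}[1]$, and no $n^{o(\sqrt{\log n})}$-time algorithm unless ETH fails.
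\end{proposition}
\begin{proof}
Suppose we look for a clique of size $\kappa$ in a graph $G$. Take the ordered pairs of vertices of $G$ as values. A pair $(a,b)$ is \emph{admissible} at the vertex $(i,j)$ of $\Gamma$ if $i=j$ and $a=b$, or if $i\ne j$ and $ab$ is an edge of $G$. The relation of an edge of $\Gamma$ requires both values to be admissible. It also requires them to agree in the first component if the two ends have the same~$i$, and in the second component if they have the same~$j$.

The solutions are exactly the assignments $(i,j)\mapsto(a_i,a_j)$ where $a_1,\ldots,a_\kappa$ form a clique. A polynomial-time algorithm for $\Pi$ would thus solve the clique problem in $2^{O(\kappa^2)}|V(G)|^{O(1)}$ time. That problem is $\mathrm{W}[1]$-complete~\cite{Book}.

Under ETH, 3-colorability of a graph with $\nu$ vertices cannot be decided in $2^{o(\nu)}$ time~\cite{IPZ,Book}. Split the vertices of such a graph into $\kappa=\lceil\nu^{1/3}\rceil$ groups of almost equal size. Let $G$ have one vertex for each group and each proper 3-coloring of that group. Join two vertices if they belong to different groups and together form a proper coloring. Then $G$ has $2^{O(\nu^{2/3})}$ vertices, and it has a clique of size $\kappa$ if and only if the given graph is 3-colorable. The resulting instance of $\Pi$ is computed in time $2^{O(\nu^{2/3})}$, and so has size $n\le2^{O(\nu^{2/3})}$. Hence $n^{o(\sqrt{\log n})}=2^{o(\nu)}$.
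\end{proof}

It therefore suffices to reduce the grid problem to the exact closure problem within the time bound above, and then to reduce the exact closure problem to each of our three problems in polynomial time.

\section{Closed sets of prescribed weight}\label{sec_closed}

Fix an instance of the grid problem. We build a digraph $D$ with one gadget for each vertex of $\Gamma$ and one for each edge. Some vertices of a gadget are \emph{items}, and no arc enters an item. Others are \emph{ports}, and no arc leaves a port. Gadgets share only ports.

The gadget of a vertex $x$ of $\Gamma$ has the vertex set $[N]^2$, together with $4N$ ports. The ports form four \emph{sides}: bottom $(i,0)$, top $(i,N+1)$, left $(0,j)$, and right $(N+1,j)$, for $i,j\in[N]$. A vertex $(i,j)\in[N]^2$ has arcs to
\[
(i-1,j)\ \text{ and }\ (i,j-1)\quad\text{if } i+j\le N+1,
\qquad
(i+1,j)\ \text{ and }\ (i,j+1)\quad\text{if } i+j\ge N+1.
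\]
So all arcs point away from the diagonal $i+j=N+1$. The items are the vertices $z_{x,a}=(a,N+1-a)$ of this diagonal, for $a\in[N]$. The vertices reachable from $z_{x,a}$ form two rectangles, which extend from $z_{x,a}$ to the lower left and upper right corners.

Number the ports of each side from $1$ to $N$, starting at whichever of these two corners lies on that side. Then $z_{x,a}$ reaches exactly the first $a$ ports of the bottom and right sides, and exactly the first $N+1-a$ ports of the left and top sides. Let $\ell_\sigma(z)$ be the number of ports of a side $\sigma$ that are reachable from an item $z$. For each side $\sigma$ of the gadget, the map $a\mapsto\ell_\sigma(z_{x,a})$ is a bijection of $[N]$.

Draw the gadget of $x$ in a small square centered at $x$. If the sum of the two coordinates of $x$ is odd, reflect the drawing from left to right.

Now let $xy$ be an edge of $\Gamma$. Let $\sigma$ and $\sigma'$ be the sides of the gadgets of $x$ and $y$ that face each other in the drawing; we call them \emph{interfaces}. The gadget of $xy$ has a new copy of $[N]^2$, with arcs from each $(i,j)$ to $(i-1,j)$ and $(i,j-1)$. Here $(i,0)$ denotes the $i$th port of $\sigma$, and $(0,j)$ denotes the $j$th port of $\sigma'$. For each $(a,b)\in R_{xy}$, we add an item $z_{xy,a,b}$ with a single arc, to the vertex
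\[
\bigl(\ell_\sigma(z_{x,a}),\ \ell_{\sigma'}(z_{y,b})\bigr).
\]
This item reaches the same ports of $\sigma$ as $z_{x,a}$, and the same ports of $\sigma'$ as $z_{y,b}$. We extend the notation $\ell_\sigma$ to these items.

\begin{lemma}\label{lem_planar}
The digraph $D$ is planar.
\end{lemma}
\begin{proof}
Each vertex gadget is a subgraph of the square grid, drawn with its ports on the boundary of its square. Color the unit squares of the integer grid containing $\Gamma$ like a chessboard. Because of the reflections, we can choose the coloring so that, in every vertex gadget, the two corners where the numbering starts point into black squares.

An edge $xy$ borders exactly one black square. So its two interfaces $\sigma$ and $\sigma'$ are both numbered starting from the end that lies in this square. Around the rectangle between them, we therefore meet the ports $N,\ldots,1$ of $\sigma$ and then the ports $1,\ldots,N$ of $\sigma'$.

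The gadget of $xy$ is a subgraph of the square grid with pendant vertices added. It can be drawn in a disk with its ports on the boundary in this same cyclic order. We draw it in the rectangle. The rectangles of different edges have disjoint interiors.
\end{proof}

Let $q<3\kappa^2$ be the number of gadgets, and number them $0,\ldots,q-1$. For a set $S$ of vertices, let $c_g(S)$ be the number of items of gadget $g$ in $S$. Consider the two equations
\begin{equation}\label{eq_count}
\sum_{g=0}^{q-1}c_g(S)=q,\qquad \sum_{g=0}^{q-1}2^g c_g(S)=2^q-1.
\end{equation}
Each of them prescribes the weight of $S$ for a suitable weight function.

\begin{lemma}\label{lem_one}
A set $S$ satisfies~\eqref{eq_count} if and only if it contains exactly one item of each gadget.
\end{lemma}
\begin{proof}
The ``if'' part is clear. Conversely, \eqref{eq_count} expresses $2^q-1$ as a sum of $q$ powers of two. As long as two terms are equal, replace them by their sum. Each replacement lowers the number of terms, and the process ends with the binary expansion of $2^q-1$, which has $q$ terms. So no replacement takes place, and each of $2^0,\ldots,2^{q-1}$ occurs exactly once.
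\end{proof}

Define a third weight function $\varphi$ as follows. Each port of an interface has weight $2$. An item $z$ has weight $-\sum_\sigma\ell_\sigma(z)$, where $\sigma$ ranges over the interfaces of its gadget. All other vertices have weight zero.

\begin{lemma}\label{lem_agree}
The grid problem has a solution if and only if some closed set $S$ of $D$ satisfies~\eqref{eq_count} and $\varphi(S)=0$.
\end{lemma}
\begin{proof}
Let $S$ be a closed set with exactly one item of each gadget. An interface $\sigma$ belongs to one vertex gadget and one edge gadget. Let $z_\sigma$ and $z'_\sigma$ be their items in $S$. Then
\begin{equation}\label{eq_phi}
\varphi(S)=\sum_\sigma\Bigl(2|S\cap\sigma|-\ell_\sigma(z_\sigma)-\ell_\sigma(z'_\sigma)\Bigr),
\end{equation}
where the sum is over all interfaces. Since $S$ is closed, $|S\cap\sigma|\ge\max\{\ell_\sigma(z_\sigma),\ell_\sigma(z'_\sigma)\}$. So the term of $\sigma$ is at least $|\ell_\sigma(z_\sigma)-\ell_\sigma(z'_\sigma)|$.

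Assume that $\varphi(S)=0$. Then $\ell_\sigma(z_\sigma)=\ell_\sigma(z'_\sigma)$ for every interface $\sigma$. Suppose $S$ contains $z_{xy,a,b}$. Since $\ell_\sigma$ is injective on the items of a vertex gadget, $S$ also contains $z_{x,a}$ and $z_{y,b}$. Hence, if we give each vertex $x$ the value $a$ for which $z_{x,a}\in S$, all relations are satisfied. By Lemma~\ref{lem_one}, this proves the ``if'' part.

Conversely, a solution of the grid problem determines one item in each gadget. Let $S$ be the set of vertices reachable from these items. It is closed. It contains no other item, because no arc enters an item, so it satisfies~\eqref{eq_count}. No arc leaves a port, so an interface $\sigma$ is reached only from $z_\sigma$ and $z'_\sigma$, and these two items reach the same ports of $\sigma$. Thus every term of~\eqref{eq_phi} is zero.
\end{proof}

\begin{proposition}\label{prp_closure}
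An instance of the grid problem can be transformed, in $2^{O(\kappa^2)}N^{O(1)}$ time, into an equivalent instance of the exact closure problem.
\end{proposition}
\begin{proof}
The digraph $D$ is planar by Lemma~\ref{lem_planar}, and it has $O(\kappa^2N^2)$ vertices. The three equations of Lemma~\ref{lem_agree} involve numbers of absolute value at most $2^q+4N$. Merge them by applying Lemma~\ref{lem_merge} twice.
\end{proof}

\section{Winding two paths around a cylinder}\label{sec_paths}

In this section we prove Theorem~\ref{thm_paths}. Let $(D,w,\tau)$ be an instance of the exact closure problem, with $D=(V,A)$ and $V\ne\emptyset$. We build an undirected graph $G$ as the union of a blue graph and a red graph. The blue path will choose a set of vertices of $D$, one row of a drawing at a time. The red path will run between consecutive rows and keep these choices consistent.

We use a \emph{visibility representation}, which exists for every planar graph and can be computed in polynomial time~\cite{RT,TT}. In it, the vertices are pairwise disjoint vertical segments. Each edge is a horizontal segment that joins the segments of its two ends and meets no other vertical segment. All endpoints have polynomially bounded integer coordinates.

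Take such a representation of $D$, double all ordinates, and extend each vertical segment upward by one unit. The properties above still hold. The integer points of the segment of $v$ are the \emph{cells} of $v$; there are at least two. We may assume that all ordinates lie in $[r]$ for some $r$, and we call the set of cells with ordinate $\rho$ \emph{row $\rho$}. The segment of an arc of $D$ joins two cells that are consecutive in a row. A \emph{tie} is a pair $(e,f)$ of cells of the same vertex, with $f$ one unit above $e$.

Each of the two graphs is given by a sequence of \emph{layers} with one or two vertices. A layer with one vertex is a \emph{joint}; joints are always new vertices. Consecutive layers are completely joined by edges, with one exception described below.

The blue sequence is the concatenation of $r$ \emph{strips}. Strip $\rho$ begins and ends with a joint. In between, it has a layer $\{e^0,e^1\}$ for each cell $e$ of row $\rho$, from left to right. If two consecutive cells are not joined by the segment of an arc, we put a joint between their layers. If they are joined by the segment of an arc, directed from the cell $e$ to the cell $f$, we put no joint and omit the edge $e^1f^0$. The first and last blue joints are $s_2$ and $t_2$.

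The red sequence also consists of $r$ strips. Strip $\rho$ begins with two joints. Then, for each tie $(e,f)$ with $e$ in row $\rho$, from left to right, it has the layer $\{e^1,f^0\}$ followed by a joint. It ends with one more joint. The first and last red joints are $s_1$ and $t_1$. Each vertex $e^1$ or $f^0$ lies in at most one red layer.

\begin{lemma}\label{lem_cylinder}
The graph $G$ has a plane embedding in which $s_1,s_2$ lie on a face $s$ and $t_1,t_2$ lie on a different face $t$.
\end{lemma}
\begin{proof}
Draw the $2r$ strips horizontally in a rectangle, from bottom to top in the order blue $1$, red $1$, blue $2$, red $2$, and so on. Each strip starts on the left side of the rectangle and ends on the right side. Draw $e^1$ just above the cell $e$ and $e^0$ just below it. A blue strip has no crossing, because one diagonal is omitted between any two consecutive two-vertex layers. Red strip $\rho$ fits between blue strips $\rho$ and $\rho+1$, since it meets only upper vertices of the former and lower vertices of the latter, both from left to right.

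The remaining edges join the end of the $j$th strip to the start of the $(j+2)$th, for $1\le j\le2r-2$. Glue a second rectangle to the left and right sides of the first, forming a cylinder, and draw these edges in it as parallel segments. The part of the second rectangle below these segments is incident with $s_1$, $s_2$, and the lower boundary of the cylinder. The part above them is incident with $t_1$, $t_2$, and the upper boundary. Capping the two boundaries with disks gives the faces $s$ and $t$.

Let $(e,f)$ be a tie. A blue path from $e^1$ to $f^0$ that follows the layers in order, together with two red edges, forms a cycle that crosses the second rectangle once. This cycle separates $s$ from $t$.
\end{proof}

A red or blue path between the corresponding terminals is \emph{monotone} if it has exactly one vertex in each layer. Let $h_1$ and $h_2$ be the numbers of edges of a monotone red path and of a monotone blue path, respectively.

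A monotone blue path is described by values $x(e)\in\{0,1\}$: it visits $e^{x(e)}$. The only restriction on $x$ is that $x(e)\le x(f)$ whenever the segment of an arc leads from $e$ to $f$. A monotone red path is described by arbitrary values $y(e,f)\in\{0,1\}$ on the ties: it visits $e^1$ if $y(e,f)=0$, and $f^0$ if $y(e,f)=1$. The two paths are disjoint if and only if
\begin{equation}\label{eq_sandwich}
x(e)\le y(e,f)\le x(f)\qquad\text{for every tie }(e,f).
\end{equation}

We now define the lengths. Let $W=1+\max_v|w(v)|$. For each $v\in V$, fix a tie $(e_v,f_v)$ consisting of cells of $v$. Every red edge has length $W$, except that the edge joining $f_v^0$ to the preceding red joint has length $W+w(v)\ge1$. A monotone red path then has length
\begin{equation}\label{eq_red}
Wh_1+\sum_{v\in V}w(v)\,y(e_v,f_v).
\end{equation}

Define integers $\beta(e)$ on the cells by the following identity of linear forms in $x$:
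\[
\sum_e\beta(e)x(e)=W\sum_{\text{ties }(e,f)}\bigl(x(f)-x(e)\bigr)-\sum_{v\in V}w(v)\,x(e_v).
\]
Put
\[
L_1=Wh_1+\tau,\qquad K=1+|L_1|+|\tau|+2\sum_e|\beta(e)|,\qquad L_2=Kh_2-\tau.
\]
Every blue edge has length $K$, except that the blue edges joining $e^1$ to the preceding layer have length $K+\beta(e)$. A monotone blue path then has length
\begin{equation}\label{eq_blue}Kh_2+\sum_e\beta(e)x(e).
\end{equation}

\begin{lemma}\label{lem_monotone}
Let $P_1$ and $P_2$ be disjoint paths in $G$, where $P_i$ joins $s_i$ to $t_i$ and has length at most $L_i$. Then $P_1$ is red and monotone, and $P_2$ is blue and monotone.
\end{lemma}
\begin{proof}
All lengths are positive, and every blue edge is longer than $L_1$. So $P_1$ is red. The red graph is a chain of edges and 4-cycles, so $P_1$ is monotone and contains every red joint. Every red edge is incident with a red joint. Hence $P_2$ is blue.

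Suppose that $P_2$ is not monotone. Then it has more than $h_2$ edges, and at most two of them are incident with any given vertex $e^1$. Its length is therefore at least $K(h_2+1)-2\sum_e|\beta(e)|>L_2$, a contradiction.
\end{proof}

\begin{proposition}\label{prp_paths}
The digraph $D$ has a closed set of weight $\tau$ if and only if $G$ has disjoint $(s_i,t_i)$-paths of length at most $L_i$, for $i=1,2$.
\end{proposition}
\begin{proof}
Let $S$ be a closed set of weight $\tau$. Set $x$ and $y$ to $1$ on the cells and ties of the vertices of $S$, and to $0$ elsewhere. Since $S$ is closed, $x$ describes a monotone blue path. Condition~\eqref{eq_sandwich} holds, so the two paths are disjoint. By \eqref{eq_red} and~\eqref{eq_blue}, their lengths are $L_1$ and $L_2$.

Conversely, consider such paths. By Lemma~\ref{lem_monotone}, they are described by some $y$ and $x$, which satisfy~\eqref{eq_sandwich}. Adding the two length bounds gives
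\[
0\ \ge\ W\sum_{\text{ties }(e,f)}\bigl(x(f)-x(e)\bigr)+\sum_{v\in V}w(v)\bigl(y(e_v,f_v)-x(e_v)\bigr).
\]
By~\eqref{eq_sandwich}, we have $x(f)\ge x(e)$ on every tie, and $0\le y(e_v,f_v)-x(e_v)\le x(f_v)-x(e_v)$ for every $v$. Since $|w(v)|\le W-1$, the right-hand side is at least $\sum_{\text{ties}}(x(f)-x(e))$. It follows that $x(e)=y(e,f)=x(f)$ for every tie.

So $x$ is constant on the cells of each vertex. Let $S$ be the set of vertices on whose cells $x$ equals~$1$. It is closed, by the restriction on $x$. The lengths of the two paths are $Wh_1+w(S)$ and $Kh_2-w(S)$. The first bound gives $w(S)\le\tau$, and the second gives $w(S)\ge\tau$.
\end{proof}

To finish, note that $L_2>L_1$. Attach to $s_1$, inside the face $s$, a pendant edge of length $L_2-L_1$, and use its new end as the terminal. Both bounds now equal $L:=L_2$. Then replace each edge by a path with as many edges as its length. All lengths are polynomial in the size of $(D,w,\tau)$, so the reduction takes polynomial time. Together with Propositions \ref{prp_grid} and~\ref{prp_closure}, this proves Theorem~\ref{thm_paths}.

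\section{Balancing a cut}\label{sec_bis}

We now prove Theorem~\ref{thm_cuts}(\ref{bis}). The directions of the arcs must be expressed in an undirected graph, and we do this with one more equation. In any digraph, let $\delta(v)$ be the indegree of $v$ minus its outdegree. Then $\delta(S)=\din(S)-\dout(S)$. So the number $d(S)$ of edges of the underlying graph with exactly one end in $S$ is
\begin{equation}\label{eq_cut}
d(S)=\delta(S)+2\dout(S).
\end{equation}

Let $(D,w,\tau)$ be an instance of the exact closure problem, with $D=(V,A)$, and let $c=|A|$. Add to $D$ a matching of $c$ \emph{spare} arcs, whose ends are new vertices of weight zero. Merge the equations $w(S)=\tau$ and $\delta(S)=c$ by Lemma~\ref{lem_merge}, and apply Lemma~\ref{lem_positive} to the result. We obtain a planar digraph $D'$ with vertex set $V'$, positive masses $m$, and an integer $\mu$.

\begin{lemma}\label{lem_cut}
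The digraph $D$ has a closed set of weight $\tau$ if and only if some $S\subseteq V'$ satisfies $m(S)=\mu$ and $d(S)\le c$.
\end{lemma}
\begin{proof}
If $m(S)=\mu$, then $w(S)=\tau$ and $\delta(S)=c$. If moreover $d(S)\le c$, then $\dout(S)=0$ by~\eqref{eq_cut}. So $S\cap V$ is closed in $D$ and has weight $\tau$.

Conversely, let $S_0$ be a closed set of $D$ of weight $\tau$. Then $0\le\delta(S_0)\le c$. Add to $S_0$ the heads of $c-\delta(S_0)$ spare arcs, and complete it with isolated vertices as in Lemma~\ref{lem_positive}. The resulting set $S$ is closed, has mass $\mu$, and satisfies $\delta(S)=c$. So $d(S)=c$ by~\eqref{eq_cut}.
\end{proof}

Let $H$ be the underlying graph of $D'$. If $m(V')\ne2\mu$, add to $H$ an isolated vertex of mass $|m(V')-2\mu|$. The total mass is then $2M$, where $M=\max\{\mu,\,m(V')-\mu\}$. A partition of $V'$ into two parts extends to a partition of $V(H)$ into two parts of mass $M$ if and only if one of its parts has mass $\mu$. By Lemma~\ref{lem_cut}, we thus have to decide whether $V(H)$ can be split into two parts of mass $M$ with at most $c$ edges between them.

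It remains to remove the masses and make the graph connected. Put
\[
h=|V(H)|,\qquad b=hc+h-1,\qquad Z=b+1+h|E(H)|.
\]
We construct a graph $G$ from $H$ in three steps.
\begin{enumerate}
\item Replace each edge $uv$ by $h$ parallel paths with two edges each. One of $u$ and $v$ is declared the \emph{owner} of their middle vertices.
\item Attach to each $v\in V(H)$ new leaves, owned by $v$, until $v$ and the vertices it owns number $Z\,m(v)$. This is possible because $v$ owns fewer than $Z$ middle vertices.
\item Connect the components by at most $h-1$ bridges between vertices of $H$.
\end{enumerate}
The graph $G$ is simple, planar, and connected, and it has $2ZM$ vertices.

\begin{proposition}\label{prp_bis}
The digraph $D$ has a closed set of weight $\tau$ if and only if $G$ has a bisection of width at most $b$.
\end{proposition}
\begin{proof}
Take a partition of $V(H)$ into two parts of mass $M$ with at most $c$ edges between them. Put each owned vertex in the part of its owner. This gives a bisection of $G$ that cuts at most $hc$ edges of the parallel paths and at most $h-1$ bridges.

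Conversely, let $X$ be a part of a bisection of width at most $b$, and let $S=X\cap V(H)$. Each owned vertex is adjacent to its owner, so at most $b$ of them are separated from their owners. Hence $|X|=ZM$ differs from $Z\,m(S)$ by at most $b<Z$, which forces $m(S)=M$. Each edge of $H$ with exactly one end in $S$ accounts for at least $h$ cut edges of $G$. Since $b<h(c+1)$, there are at most $c$ such edges.
\end{proof}

All the numbers involved are polynomial in the size of $(D,w,\tau)$. So Theorem~\ref{thm_cuts}(\ref{bis}) follows from Propositions \ref{prp_grid}, \ref{prp_closure}, and~\ref{prp_bis}.

\section{Dense subgraphs}\label{sec_dense}

Let $(D,w,\tau)$ be an instance of the exact closure problem, and apply Lemma~\ref{lem_positive}. We obtain a planar digraph $D'$, masses $m$, and an integer $\mu$, such that $D$ has a closed set of weight $\tau$ if and only if $D'$ has a closed set of mass $\mu$. Each mass $m(v)$ is at least three and at least the degree of $v$.

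In a plane drawing of $D'$, replace each vertex $v$ by a \emph{cluster} with vertex set $\ZZ/2m(v)\ZZ$ and arcs $(i,i+1)$ and $(i,i+2)$ for all $i$. The underlying graph of a cluster is an antiprism. We draw it with the even vertices on its outer cycle. Attach the arcs of $D'$ incident with $v$ to distinct even vertices, respecting their cyclic order. Whenever an arc leaving $v$ is attached to $i$, delete the arc $(i,i+2)$.

The resulting digraph $D''$ is planar, and all its outdegrees equal two. Its underlying graph $G$ is simple and has maximum degree at most five.

\begin{proposition}\label{prp_dense}
The digraph $D$ has a closed set of weight $\tau$ if and only if some set of $2\mu$ vertices of $G$ spans at least $4\mu$ edges.
\end{proposition}
\begin{proof}
A set $X$ of vertices spans exactly $2|X|-\dout(X)$ edges, where $\dout$ refers to $D''$. So it spans at least $2|X|$ edges if and only if it is closed in $D''$. The arcs $(i,i+1)$ make each cluster strongly connected. Hence the closed sets of $D''$ are exactly the unions of the clusters of a closed set $S$ of $D'$. Such a union has $2m(S)$ vertices.
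\end{proof}

With Propositions \ref{prp_grid} and~\ref{prp_closure}, this proves Theorem~\ref{thm_cuts}(\ref{dense}).

\section*{Conclusion}

We have shown that, unless $\mathrm{FPT}=\mathrm{W}[1]$, three problems on unweighted planar graphs cannot be solved in polynomial time: minimizing the longer of two disjoint paths between two faces, minimum bisection, and densest $k$-subgraph. Under ETH, none of them can be solved in $n^{o(\sqrt{\log n})}$ time.

The path problem is also at least as hard as planar bisection. Given a planar graph with $n$ vertices, subdivide each edge $uv$ by a vertex $z$, and direct the two new edges toward $z$. If $x$ is the indicator vector of a closed set, then $2x(z)-x(u)-x(v)\ge|x(u)-x(v)|$, with equality when $x(z)=\max\{x(u),x(v)\}$. So the minimum width of a bisection is the least possible sum of the left-hand sides over the closed sets that contain $n/2$ original vertices. By Lemma~\ref{lem_merge} and Section~\ref{sec_paths}, each candidate value can be tested with one instance of the path problem.

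Several questions remain. Are these problems NP-hard, or can they be solved in quasi-polynomial time? Each of our gadgets uses one bit of the weights, so only logarithmically many gadgets fit in an instance of polynomial size; a proof of NP-hardness would have to avoid this limitation. If quasi-polynomial algorithms exist, is $\sqrt{\log n}$ the right exponent? Finally, our two paths need a cylinder to wind around. Does the algorithm of~\cite{HP} extend to every fixed number of pairs whose terminals all lie on one face?

\end{document}
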